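\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\O}{\mathcal O}
\newcommand{\Sol}{\mathcal S}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}

\title{\sf Noether's problem for unitriangular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q$ be a prime power which is neither a prime nor $4$, and let $n\ge 4$.
We show that Noether's problem over $\C$ has a negative answer for the group
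of unitriangular $n\times n$ matrices over $\F_q$. The unramified Brauer
group vanishes, and the obstruction lies in degree three. If the
characteristic of $\F_q$ is large, there is an obstruction in every degree
from $3$ to $n-1$.
\end{abstract}

\section*{Introduction}

Let $G$ be a finite group and $k$ a field. Let $G$ permute indeterminates
$X_g$, $g\in G$, by translation, and write $k(G)$ for the field of invariant
rational functions. Noether's problem asks whether $k(G)$ is rational over
$k$. We study it for the group $U_n(q)$ of upper unitriangular $n\times n$
matrices over the field with $q=p^f$ elements.

Over $\C$, negative answers have been obtained from unramified cohomology.
The first ones are due to Saltman \cite{Sa1}, who used the unramified Brauer
group. Bogomolov \cite{Bo} then expressed this group in terms of $G$.
Colliot-Th\'el\`ene and Ojanguren \cite{CO} introduced the higher unramified
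cohomology groups, and Peyre \cite{Pe2} constructed $p$-groups for which the
first obstruction has degree three. Smaller groups of this kind were found by
Hoshi, Kang, and Yamasaki \cite{HKY1}, \cite{HKY2}. In arbitrary degree, there
are Asok's unirational varieties \cite{As}, and the survey \cite{Ho} asks for
analogues among the fields $\C(G)$. As for unitriangular groups, Michailov
\cite{Mi} answered a question of Kang and Kunyavski\u\i\ \cite{KK} by showing
that the unramified Brauer group of $\C(U_n(p))$ is zero. We know of no pair
$(n,q)$ for which $\C(U_n(q))$ has previously been shown to be irrational.

Here we prove that $\C(U_n(q))$ is not even retract rational if $n\ge4$,
$f\ge2$, and $q\ne4$. The obstruction is explicit. The entries
$x_1,\dots,x_{n-1}$ just above the diagonal are homomorphisms
$U_n(q)\to\F_q$. We take the cup product of $x_1$, a Frobenius twist of $x_2$,
and $x_3$. It is easily seen to be unramified, and the work lies in showing
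that it survives in the cohomology of the function field. Longer products of
the same shape give obstructions in higher degrees.

There are three reasons for looking at these groups. First, they are basic
objects of Galois theory. Every finite $p$-group embeds into one of them, and
homomorphisms to them encode the vanishing of Massey products \cite{Dw}. For
$n$ and $q$ as above, our result excludes generic Galois extensions with group
$U_n(q)$ over every field of characteristic zero.

Second, $U_n(q)$ is a Sylow $p$-subgroup of $\mathrm{GL}_n(\F_q)$. Bogomolov,
Petrov, and Tschinkel \cite{BPT} proved vanishing theorems for the unramified
cohomology of finite groups of Lie type by passing to Sylow subgroups. Over
$\C$, they treat $\mathrm{GL}_n(\F_q)$ at the primes different from $p$. We
find that, at $p$, the required vanishing for the Sylow subgroup is false.

Finally, the non-vanishing proofs may be of use elsewhere. In degree three, the
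classes that die in the function field are generated by Chern classes, and we
separate our class from these by its weight under the diagonal torus. In higher
degrees we have no such description. Instead, we construct a representation
into $U_n(q)$ of the Galois group of a $p$-adic function field, and we detect
the class by logarithmic derivatives. The relation between symbols and
differential forms goes back to Bloch and Kato \cite{BK}. It was used to prove
non-vanishing at a generic point by Bloch and Esnault \cite{BE}; see also
\cite{FKW}.

Our classes need a non-trivial automorphism of $\F_q$ and three entries above
the diagonal. We do not decide the problem for prime $q$, for $q=4$, or for
$n=3$.

\subsection*{Notations and conventions}

Throughout, $p$ is a prime and $q=p^f$. Unless stated otherwise, all ground
fields contain $\C$, roots of unity are fixed, and coefficient modules carry
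the trivial action. We write $\Gal(F)$ for the absolute Galois group of $F$,
and $(a)\in H^1(F,\Z/p)$ for the Kummer class of $a\in F^*$. The norm residue
theorem \cite{Vo} identifies $H^d(F,\Z/p)$ with the Milnor group
$K_d^M(F)/p$. It also implies that $H^d(F,\Z/p)\to H^d(F,\Q/\Z)$ is injective.

For a group or a field, $H^*(-,\F_q)=\F_q\otimes H^*(-,\Z/p)$ is a graded
commutative $\F_q$-algebra. An element $x\in H^1(-,\F_q)$ is a homomorphism to
$\F_q$, and $x^{(s)}$, $s\in\Z/f$, denotes its composition with
$\lambda\mapsto\lambda^{p^s}$. In the cohomology of a field we have
$x\cup x=0$, also for $p=2$, because $(a)\cup(a)=(a)\cup(-1)=0$.
Commutators are $[g,h]=ghg^{-1}h^{-1}$.

\section{Statement of the main results}

\subsection*{Unramified cohomology}

Let $M$ be one of $\Z/p$, $\F_q$, and $\Q/\Z$. A class in $H^d(F,M)$ is
\emph{unramified} if its residue vanishes at every discrete valuation of rank
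one on $F$ which is trivial on $\C$. These classes form the group
$H^d_\nr(F,M)$. A class in $H^d(G,M)$ is \emph{negligible} if its inflation to
$H^d(\C(G),M)$ is zero. We use the following known results.

\begin{enumerate}
\item[(A)] Rational and stably rational fields are retract rational. If $F$ is
retract rational over $\C$, then $H^d_\nr(F,M)=0$ for $d>0$
(\cite{CO}; \cite{Me}, Prop.~2.15).
\item[(B)] A class $\alpha\in H^d(G,M)$ is negligible if and only if
$\rho^*\alpha=0$ for every field $F\supset\C$ and every continuous
homomorphism $\rho\colon\Gal(F)\to G$ (Serre; see \cite{GMS} and \cite{Pe2},
\S2).
\item[(C)] Under the isomorphism $H^3(G,\Q/\Z)\cong H^4(G,\Z)$, the negligible
classes correspond to the subgroup $\Ch(G)$ generated by the second Chern
classes of the complex representations of $G$ (\cite{Pe1}, \S3.1; see also
\cite{To} and \cite{Pe2}, \S4).
\item[(D)] The group $H^2_\nr(\C(G),\Q/\Z)$ is isomorphic to the group of those
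classes in $H^2(G,\Q/\Z)$ which vanish on all abelian subgroups of $G$
\cite{Bo}.
\end{enumerate}

\subsection*{The main results}

\begin{Thm}\label{main}
Suppose that $q$ is not a prime, $q\ne4$, and $n\ge4$. Then
\[
H^3_\nr\bigl(\C(U_n(q)),\Z/p\bigr)\ne0 .
\]
In particular, $\C(U_n(q))$ is not retract rational, hence not stably
rational, over $\C$.
\end{Thm}

\begin{Thm}\label{higher}
Suppose that $q$ is not a prime, $3\le d\le n-1$, and $p>3d$. Then
\[
H^d_\nr\bigl(\C(U_n(q)),\Z/p\bigr)\ne0 .
\]
\end{Thm}

The classical obstruction does not see this. The following statement is
Michailov's theorem when $q$ is a prime.

\begin{Prop}\label{brauer}
For all $n$ and $q$, one has $H^2_\nr(\C(U_n(q)),\Q/\Z)=0$.
\end{Prop}

\begin{Cor}\label{cor}
Let $P$ be a Sylow $p$-subgroup of one of the following groups:
\begin{itemize}
\item a Chevalley group over $\F_q$ of type $A_l$ $(l\ge3)$, $B_l$, $C_l$,
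$D_l$ $(l\ge4)$, $E_6$, $E_7$, or $E_8$, where $q$ is neither a prime nor $4$;
\item a unitary group $\mathrm{SU}_n(q)$, where $n\ge8$ and $q\ne2$ is any
power of $p$.
\end{itemize}
Then the following hold.

{\rm i)} For every field $k$ of characteristic zero, $k(P)$ is not retract
rational over $k$, and there is no generic Galois extension with group $P$
over $k$.

{\rm ii)} The integral Hodge conjecture fails in degree four on every smooth
projective model of $\C(P)$.
\end{Cor}

\subsection*{Concluding remarks}

The class used for Theorem~\ref{main} is not invariant under the diagonal
torus. It therefore does not extend to $\mathrm{GL}_n(\F_q)$, and we make no
claim about the unramified cohomology of the groups of Lie type themselves.

For $q=4$, the only non-trivial Frobenius twist is $\lambda\mapsto\lambda^2$.
This is exactly the twist for which the weight argument of
Section~\ref{weights} breaks down.

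\section{Cup products of the entries above the diagonal}

\subsection*{The unramified classes}

Let $x_i\in H^1(U_n(q),\F_q)$ be the homomorphism $g\mapsto g_{i,i+1}$. The
formula
\[
(gh)_{i,i+2}=g_{i,i+2}+h_{i,i+2}+x_i(g)x_{i+1}(h)
\]
shows that
\begin{equation}\label{rel}
x_i\cup x_{i+1}=0,\qquad i=1,\dots,n-2 .
\end{equation}
For $3\le d\le n-1$ and $\underline s=(s_1,\dots,s_d)\in(\Z/f)^d$, put
\[
\omega_{\underline s}:=x_1^{(s_1)}\cup\dots\cup x_d^{(s_d)}
\in H^d(U_n(q),\F_q).
\]
The next statement is in the spirit of the criteria in \cite{CO} and
\cite{Pe2}.

\begin{Prop}\label{unram}
If $s_1=s_3$, then $\rho^*\omega_{\underline s}$ is unramified for every field
$F\supset\C$ and every continuous homomorphism $\rho\colon\Gal(F)\to U_n(q)$.
\end{Prop}

\begin{proof}
We omit $\rho^*$ from the notation. After completing at the valuation in
question, we have $F=\kappa((\varpi))$ and
\[
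H^*(F,\F_q)=H^*(\kappa,\F_q)\oplus(\varpi)\cup H^{*-1}(\kappa,\F_q).
\]
The residue is the projection onto the second summand. Write
$x_i=y_i+v_i\cdot(\varpi)$ with $y_i\in H^1(\kappa,\F_q)$ and $v_i\in\F_q$.
Taking residues in \eqref{rel} gives $v_iy_{i+1}=v_{i+1}y_i$, and thus
\[
v_ix_{i+1}=v_{i+1}x_i,\qquad i=1,\dots,d-1 .
\]

If $v_1=\dots=v_d=0$, then $\omega_{\underline s}$ lies in the first summand.
If some but not all of $v_1,\dots,v_d$ vanish, there are neighbouring indices
$i,j\le d$ with $v_i=0$ and $v_j\ne0$. Then $x_i=0$, so that
$\omega_{\underline s}=0$. If none of them vanishes, then $x_3$ is a scalar
multiple of $x_1$. Since $s_1=s_3$, the class $x_3^{(s_3)}$ is a scalar
multiple of $x_1^{(s_1)}$, and again $\omega_{\underline s}=0$.
\end{proof}

\begin{Cor}\label{reduction}
Suppose that $s_1=s_3$ and that
$\omega_{\underline s}\in H^d(U_{d+1}(q),\F_q)$ is not negligible. If a finite
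group $P$ admits a split surjection onto $U_{d+1}(q)$, then
$H^d_\nr(\C(P),\Z/p)\ne0$. This applies to $P=U_n(q)$ for all $n\ge d+1$.
\end{Cor}

\begin{proof}
By (B) and the existence of a section, the pullback of
$\omega_{\underline s}$ to $P$ is not negligible. Its image in
$H^d(\C(P),\F_q)$ is unramified by Proposition~\ref{unram}, and
$\F_q\cong(\Z/p)^f$. For $P=U_n(q)$, project onto the upper left block.
\end{proof}

\subsection*{Proof of Proposition~\ref{brauer}}

We follow Steinberg's method for splitting central extensions \cite{St}. The
group $U_n(q)$ is generated by the elementary matrices $e_{ij}(a)$, $i<j$,
$a\in\F_q$. They satisfy
\begin{gather*}
e_{ij}(a)e_{ij}(b)=e_{ij}(a+b),\qquad [e_{ij}(a),e_{jk}(b)]=e_{ik}(ab),\\
[e_{ij}(a),e_{kl}(b)]=1\quad\text{if } j\ne k \text{ and } i\ne l .
\end{gather*}
These are defining relations, because they allow one to bring every word into
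a normal form with one factor for each pair $i<j$.

Consider a central extension of $U_n(q)$ by $\Q/\Z$ which splits over all
abelian subgroups. In it, lifts of commuting elements commute. By (D), we have
to show that the extension splits. For $i<j<k$, let $c_{ijk}(a,b)$ be the
commutator of lifts of $e_{ij}(a)$ and $e_{jk}(b)$. It is a lift of
$e_{ik}(ab)$, so it commutes with the lifts of all $e_{ij}(a')$ and
$e_{jk}(b')$. Hence it is a homomorphism in each of $a$ and $b$. The elements
$e_{ij}(a)e_{jk}(ab)$ and $e_{ij}(1)e_{jk}(b)$ commute, and this gives
\[
c_{ijk}(a,b)=c_{ijk}(1,ab).
\]

Next, let $i<j<k<l$, and let $x,y,z$ be lifts of $e_{ij}(1)$, $e_{jk}(1)$,
$e_{kl}(a)$. Put $u=[x,y]$ and $w=[y,z]$. Then $x$ commutes with $z$, and $w$
commutes with $u$ and with $[u,z]$. Therefore
\[
xwx^{-1}=[uy,z]=uwu^{-1}[u,z]=[u,z]\,w ,
\]
which says that $c_{ijl}(1,a)=c_{ikl}(1,a)$.

For $k\ge i+2$, we can thus lift $e_{ik}(a)$ to $c_{ijk}(1,a)$, independently
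of $j$. For each of the abelian groups $e_{i,i+1}(\F_q)$, we choose any
splitting. These lifts satisfy the defining relations, so the extension
splits.\qed

\section{Proof of Theorem~\ref{main}}\label{weights}

In this section, $G=U_4(q)$, $f\ge2$, and $q\ne4$. Set $s=1$ if $p$ is odd and
$s=2$ if $p=2$, and let $r=p^s$. Then
\begin{equation}\label{r}
r\not\equiv1\quad\text{and}\quad r\not\equiv1+p^l\pmod{q-1}
\qquad\text{for all } l\ge0 .
\end{equation}
The first assertion holds because $1<r<q-1$. For odd $p$, the second one
follows by reduction modulo $p-1$. For $p=2$, we have $q\ge8$, and the numbers
$1+2^l$, $0\le l<f$, are smaller than $q-1$ and different from $4$. Note that
\eqref{r} includes $r\not\equiv2$. We will show that
\[
\omega:=x_1\cup x_2^{(s)}\cup x_3\in H^3(G,\F_q)
\]
is not negligible.

\subsection*{Weights}

The group $T=(\F_q^*)^3$ acts on $G$ by automorphisms: the element
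$\tau=(\tau_1,\tau_2,\tau_3)$ multiplies the entry $g_{ij}$, $i<j$, by
$\tau_i\cdots\tau_{j-1}$. It acts on cohomology by pullback. We identify the
characters $T\to\F_q^*$ with their vectors of exponents in $(\Z/(q-1))^3$.
Then $\tau^*\omega=\theta(\tau)\omega$, where
\[
\theta=(1,r,1).
\]

Let $M$ be a finite abelian $p$-group with an action of $T$. A character
\emph{occurs} in $M$ if it has a non-zero eigenspace in $\F_q\otimes S$ for
some composition factor $S$ of the $T$-module $M$. The same characters occur
in $M$, in $M/pM$, and in the $p$-torsion subgroup $M[p]$. Since $T$ has
exponent $q-1$, the space $\F_q\otimes M/pM$ is the direct sum of its
eigenspaces.

For a non-empty interval $I\subset\{1,2,3\}$, let $\mathbf 1_I$ be its
indicator vector.

\begin{Lem}\label{notsum}
The character $\theta$ is neither of the form $p^k\mathbf 1_I$ nor of the form
$p^k\mathbf 1_I+p^l\mathbf 1_J$.
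\end{Lem}

\begin{proof}
All coordinates of $\theta$ are non-zero, so the intervals involved would have
to cover $\{1,2,3\}$. As $r\not\equiv1$, one of them would have to contain
exactly one of the indices $1,2$, and one of them exactly one of the indices
$2,3$. This leaves the pair $\{1,2\}$, $\{2,3\}$ and the pair $\{1,2,3\}$,
$\{2\}$. The first pair forces $r\equiv2$, and the second one forces
$r\equiv1+p^l$ for some $l$. Both contradict \eqref{r}.
\end{proof}

\begin{Lem}\label{groupcoh}
The character $\theta$ does not occur in $H^2(G,\Z/p)$, and $\omega\ne0$.
\end{Lem}

\begin{proof}
Let $G=G_1\supset G_2\supset G_3\supset G_4=1$ be the lower central series,
and let $E=\prod_k G_k/G_{k+1}\cong\F_q^6$. The characters occurring in
$H^1(E,\Z/p)$ are the $p^k\mathbf 1_I$. The group $H^2(E,\Z/p)$ is spanned by
Bocksteins and cup products of classes of degree one. By Lemma~\ref{notsum},
$\theta$ does not occur in it.

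Consider, for $k=2,3$, the $T$-equivariant Hochschild--Serre spectral sequence
\[
H^a(G/G_k,\Z/p)\otimes H^b(G_k/G_{k+1},\Z/p)\ \Longrightarrow\
H^{a+b}(G/G_{k+1},\Z/p).
\]
By induction on $k$ and the K\"unneth formula, every character occurring in
total degree $m$ occurs in $H^m(\prod_{j\le k}G_j/G_{j+1},\Z/p)$, hence in
$H^m(E,\Z/p)$. So $\theta$ does not occur in total degree two, which gives the
first assertion.

It also follows that, after tensoring with $\F_q$, no differential hits the
$\theta$-eigenspace in bidegree $(3,0)$. Thus the inflation map
$H^3(G/G_2,\F_q)\to H^3(G,\F_q)$ is injective on the $\theta$-eigenspace. On
$G/G_2=\F_q\times\F_q\times\F_q$, the class $\omega$ is a product of non-zero
classes coming from the three factors. It is non-zero by the K\"unneth
formula.
\end{proof}

\subsection*{Chern classes}

\begin{Lem}\label{reps}
For every irreducible complex representation $V$ of $G$, there are an element
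$\tau\in T$ with $\theta(\tau)\ne1$ and a one-dimensional representation $L$
such that $\tau^*V\cong V\otimes L$.
\end{Lem}

\begin{proof}
We are free to twist $V$ by one-dimensional representations. Write
$G=A\rtimes B$, where $A$ is defined by $g_{12}=g_{34}=0$ and
$B=e_{12}(\F_q)\times e_{34}(\F_q)$. Both groups are abelian and stable under
$T$. By Mackey's method (\cite{Se2}, \S8.2),
\[
V\cong\Ind_{A\rtimes B_\varphi}^G(\varphi\otimes\psi).
\]
Here $\varphi$ is a character of $A$, $B_\varphi$ is its stabilizer in $B$,
and $\psi$ is a character of $B_\varphi$. As $\psi$ extends to $B=G/A$, we may
assume that $\psi=1$. Call the resulting representation $V_\varphi$. It
depends only on the $B$-orbit of $\varphi$, and
$\tau^*V_\varphi\cong V_{\tau^*\varphi}$.

Fix a non-trivial character $\mathbf e\colon\F_q\to\C^*$, and write
\[
\varphi(g)=\mathbf e(a_{13}g_{13}+a_{14}g_{14}+a_{23}g_{23}+a_{24}g_{24}).
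\]
The group $e_{12}(\F_q)$ adds arbitrary multiples of $(a_{13},a_{14})$ to
$(a_{23},a_{24})$. The group $e_{34}(\F_q)$ adds arbitrary multiples of
$(a_{14},a_{24})$ to $(a_{13},a_{23})$. So we may assume that $a_{14}=0$ or
that $a_{13}=a_{24}=0$. Twisting by the character
$g\mapsto\mathbf e(-a_{23}g_{23})$ of $G$, we achieve $a_{23}=0$ as well.

Let $\lambda$ generate $\F_q^*$. If $a_{14}=0$, then $\varphi$ is fixed by
$\tau=(\lambda^{-1},\lambda,\lambda^{-1})$, and $\theta(\tau)=\lambda^{r-2}$.
If $a_{13}=a_{24}=0$, then $\varphi$ is fixed by
$\tau=(\lambda^{-1},\lambda,1)$, and $\theta(\tau)=\lambda^{r-1}$. In both
cases $\theta(\tau)\ne1$, by \eqref{r}.
\end{proof}

\begin{Prop}\label{chern}
The character $\theta$ does not occur in $\Ch(G)$.
\end{Prop}

\begin{proof}
Let $D\subset\Ch(G)$ be generated by the products
$c_1(L)c_1(L')=c_2(L\oplus L')$, with $L$ and $L'$ of dimension one. It is a
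quotient of the tensor square of $\Hom(G/G_2,\C^*)$. By Lemma~\ref{notsum},
$\theta$ does not occur in $D$.

We have $c_1(V)=c_1(\det V)$. The usual formulas for Chern classes therefore
give
\[
c_2(V\oplus V')\equiv c_2(V)+c_2(V'),\qquad c_2(V\otimes L)\equiv c_2(V)
\pmod D .
\]
By Lemma~\ref{reps}, the group $M=\Ch(G)/D$ has a set of generators each of
which is fixed by some $\tau$ with $\theta(\tau)\ne1$. The component of such a
generator in the $\theta$-eigenspace of $\F_q\otimes M/pM$ is zero. So this
eigenspace vanishes.
\end{proof}

\subsection*{End of the proof}

Let $N\subset H^3(G,\Z/p)$ be the group of negligible classes. It is stable
under $T$, by (B). Consider the exact sequence
\[
H^2(G,\Q/\Z)\longrightarrow H^3(G,\Z/p)\longrightarrow H^3(G,\Q/\Z).
\]
The $p$-torsion of the left hand group is a quotient of $H^2(G,\Z/p)$. Hence
$\theta$ does not occur in the left hand group, by Lemma~\ref{groupcoh}. The
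image of $N$ in the right hand group lies in $\Ch(G)$, by (C). With
Proposition~\ref{chern}, we conclude that $\theta$ does not occur in $N$.

Since $\omega$ is a non-zero eigenvector for $\theta$, it does not belong to
$\F_q\otimes N$. So $\omega$ is not negligible, and Theorem~\ref{main} follows
from Corollary~\ref{reduction}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
The group $P$ is the semidirect product of the unipotent radical of any
standard parabolic subgroup and a Sylow $p$-subgroup of its Levi factor. In
the first case, the Dynkin diagram has a subdiagram of type $A_3$. This gives
a split surjection $P\to U_4(q)$. In the second case, the stabilizer of a
four-dimensional totally isotropic subspace gives a split surjection
$P\to U_4(q^2)$. By Corollary~\ref{reduction} and the proof above,
$H^3_\nr(\C(P),\Z/p)\ne0$. Hence also $H^3_\nr(\C(P),\Q/\Z)\ne0$.

i) If $k(P)$ were retract rational, the same would hold over a finitely
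generated subfield of $k$. This subfield embeds into $\C$, and we get a
contradiction to (A). Over an infinite field, the existence of a generic
Galois extension is equivalent to the retract rationality of $k(P)$
(\cite{Sa2}, Thm.~3.12).

ii) For a unirational smooth projective complex variety, $H^3_\nr$ with
coefficients in $\Q/\Z$ is isomorphic to the group of integral Hodge classes
of degree four modulo algebraic classes \cite{CV}.
\end{proof}

\section{Proof of Theorem~\ref{higher}}

Now let $f\ge2$, $d\ge3$, and $p>3d$. By (B) and Corollary~\ref{reduction}, it
suffices to find a field $K\supset\C$, a continuous homomorphism
$\rho\colon\Gal(K)\to U_{d+1}(q)$, and a tuple $\underline s$ with $s_1=s_3$
such that $\rho^*\omega_{\underline s}\ne0$.

\subsection*{Logarithmic derivatives}

Identify $\C$, as an abstract field, with the completed algebraic closure
$\C_p$ of $\Q_p$. Normalize the valuation by $v(p)=1$. Let $K$ be the
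completion of $\C_p(t_1,\dots,t_d)$ for the Gauss valuation, and let
$K_i\subset K$ be the closure of $\C_p(t_i)$. We extend $v$ to an algebraic
closure $\ol K$, and we write $\O_L$ for the valuation ring of a subfield $L$.
The fields $\C_p$ and $\ol K$ have the same value group $\Q$. The residue
field of $K_i$ is $\kappa_i=\ol\F_p(t_i)$.

The derivations $\partial_j=\partial/\partial t_j$ satisfy
$v(\partial_ja)\ge v(a)$, so they extend continuously to $K$. For $j\ne i$,
$\partial_j$ vanishes on $K_i$. The Teichm\"uller map $\lambda\mapsto[\lambda]$
induces a ring homomorphism $\F_q\to\O_K/p$. We obtain $\F_q$-linear maps
\begin{align*}
\delta_i\colon H^1(K_i,\F_q)&\longrightarrow\O_K/p,&
\lambda\otimes(a)&\longmapsto[\lambda]\,\frac{\partial_ia}{a},\\
\Delta\colon H^d(K,\F_q)&\longrightarrow\O_K/p,&
\lambda\otimes(a_1)\cup\dots\cup(a_d)&\longmapsto
[\lambda]\det\Bigl(\frac{\partial_ja_i}{a_i}\Bigr).
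\end{align*}
Indeed, the determinant lies in $\O_K$, is a homomorphism in each
$a_i\in K^*$, and vanishes if $a_i+a_k=1$ for some $i\ne k$. So $\Delta$ is
well defined by the norm residue theorem. For classes $y_i\in H^1(K_i,\F_q)$,
restricted to $K$, we have
\begin{equation}\label{product}
\Delta(y_1\cup\dots\cup y_d)=\delta_1(y_1)\cdots\delta_d(y_d).
\end{equation}
A non-zero element of $\O_K/p$ has a well defined valuation, which is smaller
than $1$.

\begin{Lem}\label{ram}
Let $c\in\C_p$ satisfy $m:=-v(c)>1/(p-1)$, and let $z$ be a root of
$z^q-z=ct_i$. Let $x\in H^1(K_i,\F_q)$ be a homomorphism whose kernel is the
stabilizer of $z$. Assume that $v(\gamma z-z)\ge0$ for all
$\gamma\in\Gal(K_i)$. Then there is an $s\in\Z/f$ such that
$\delta_i(x^{(s)})$ is non-zero, of valuation at most $p/(p-1)-m$.
\end{Lem}

\begin{proof}
The extension $L=K_i(z)$ of $K_i$ is Galois. The element $y=z/c^{1/q}$
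satisfies $y^q-c^{1/q-1}y=t_i$. Hence it is integral, and its residue class is
a $q$-th root of $t_i$. It follows that $[L:K_i]=q$, and that the residue
classes of $1,y,\dots,y^{q-1}$ are linearly independent over $\kappa_i$. In
particular, $\O_L=\O_{K_i}[y]$, and $x$ is surjective. Our assumption gives
$v(\gamma y-y)\ge m/q$ for all $\gamma$.

The composition of $x$ with the trace $\F_q\to\F_p$ is a non-zero Kummer class,
\[
\sum_{s\in\Z/f}x^{(s)}=(a).
\]
Multiplying $a$ by an element of $\C_p^*$, we may assume that $v(a)=0$. Let
$b^p=a$, $L'=K_i(b)\subset L$, and $H=\Gal(L/L')$. The group $H$ has order
$q/p$. We claim that
\begin{equation}\label{break}
v(\gamma w-w)\ge m/p\qquad\text{for all } w\in\O_{L'},\ \gamma\in\Gal(L/K_i).
\end{equation}
The argument is Tate's (\cite{Se1}, IV, \S1). Write $w=g(y)$ with
$g\in\O_{K_i}[Y]$. The monic polynomial $\prod_{\eta\in H}(Y-\eta y)$ divides
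$g(Y)-w$ in $\O_L[Y]$. Apply $\gamma$ to the coefficients and substitute
$Y=y$. We see that $\prod_{\eta\in H}(y-\gamma\eta y)$ divides $w-\gamma w$,
which proves \eqref{break}.

Let $k\in\O_{K_i}$ be the constant coefficient of $b$ in the basis
$1,y,\dots,y^{q-1}$. Then $b=k+\eps w$, where $\eps\in\C_p^*$,
$v(\eps)\ge0$, and $w\in\O_{L'}$ is a unit whose residue class $\ol w$ is not
in $\kappa_i$. Choose $\gamma$ with $\gamma b\ne b$. Then $\gamma b/b$ is a
primitive $p$-th root of unity, so that $v(\gamma b-b)=1/(p-1)$. By
\eqref{break},
\[
v(\eps)\le\frac1{p-1}-\frac mp .
\]
In particular, $v(p\eps)>v(\eps^p)$. Expanding $(k+\eps w)^p$, we find
$a=k^p+\eps^pu$, where $u\in\O_{K_i}$ has the residue class $\ol w^{\,p}$.
This class is not a $p$-th power in $\kappa_i$, so $\partial_iu$ is a unit.
Now
\[
\partial_ia\equiv\eps^p\,\partial_iu\pmod p,\qquad
v(\eps^p)\le\frac p{p-1}-m<1 .
\]
Thus $\sum_s\delta_i(x^{(s)})$ is non-zero of valuation $v(\eps^p)$, and one
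of the summands has at most this valuation.
\end{proof}

\subsection*{The Galois representation}

We obtain $\rho$ from the action of $\Gal(K)$ on the solutions of a system of
equations which is additive modulo $p$. Such systems are familiar from the
work of Raynaud \cite{Ra} and of Fontaine and Laffaille \cite{FL}. We prove
what we need directly. Fix $\pi,\xi\in\C_p$ with
\[
v(\pi)=\frac{p-2}{p-1},\qquad \xi^{q-1}=\pi .
\]
Let $\mathfrak b=(p/\pi)\O_{\ol K}$. This is the ideal of elements of
valuation at least $1/(p-1)$. For a vector $X$, let $X^{[p]}$ be the vector of
the $p$-th powers of its entries, and let $v(X)$ be the minimum of the
valuations of its entries.

\begin{Lem}\label{hensel}
Let $A$ be an invertible $N\times N$ matrix over $K$ such that $A$ and
$\pi A^{-1}$ have entries in $\O_K$. Then reduction modulo $\mathfrak b$ maps
the set
\[
\{\,X\in\O_{\ol K}^N\mid X^{[p]}=AX\,\}
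\]
bijectively onto an additive subgroup of $(\O_{\ol K}/\mathfrak b)^N$.
\end{Lem}

\begin{proof}
Put $\Phi(Y)=A^{-1}Y^{[p]}$. For $x\in\O_{\ol K}$ and $e\in\mathfrak b$, we
have $v((x+e)^p-x^p)\ge v(e)+1$. Hence
\[
v\bigl(\Phi(Y)-\Phi(Y')\bigr)\ge v(Y-Y')+\frac1{p-1}
\]
for integral vectors $Y$ and $Y'$ which are congruent modulo $\mathfrak b$.
The solutions are the fixed points of $\Phi$, so this proves injectivity.

Let $Y$ be the sum of two solutions. Then $Y^{[p]}\equiv AY$ modulo $p$, so
that $\Phi(Y)\equiv Y$ modulo $\mathfrak b$. The iterates $\Phi^j(Y)$ lie in a
finite, hence complete, extension of $K$. They converge to a solution which is
congruent to $Y$ modulo $\mathfrak b$. So the image contains $0$ and is closed
under addition. It is a subgroup, because $p$ annihilates
$\O_{\ol K}/\mathfrak b$.
\end{proof}

Define $\sigma(i)\in\Z/f$ to be $0$ for odd $i$ and $1$ for even $i$. Since
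$f\ge2$, we have $\sigma(i)\ne\sigma(i+1)$. For an interval
$I\subset\{1,\dots,d+1\}$, consider the following equations in the unknowns
$X_{s,i}$, $s\in\Z/f$, $i\in I$:
\begin{equation}\label{system}
X_{s,i}^p=
\begin{cases}
X_{s+1,i}&\text{if } s\ne\sigma(i),\\
\pi X_{s+1,i}+t_iX_{s+1,i+1}&\text{if } s=\sigma(i).
\end{cases}
\end{equation}
The term with $t_i$ is omitted if $i+1\notin I$. Let $\Sol_I$ be the set of
solutions in $\O_{\ol K}$.

Write the right hand sides as $Y=AX$. For $s=\sigma(i)$ and $i+1\in I$, we
have $s\ne\sigma(i+1)$, and therefore
\[
X_{s+1,i}=\pi^{-1}(Y_{s,i}-t_iY_{s,i+1}).
\]
In all other cases, $X_{s+1,i}$ equals $Y_{s,i}$ or $\pi^{-1}Y_{s,i}$. So
$\pi A^{-1}$ is integral, whatever the length of $I$. By Lemma~\ref{hensel},
$\Sol_I$ is an abelian group. The rule
\[
\lambda\cdot(X_{s,i})=\bigl([\lambda]^{p^s}X_{s,i}\bigr),\qquad\lambda\in\F_q,
\]
preserves \eqref{system}. Modulo $\mathfrak b$, it is additive in both
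$\lambda$ and $X$. Thus $\Sol_I$ is an $\F_q$-vector space, on which $\Gal(K)$
acts linearly.

Put $Z_i=X_{\sigma(i)+1,i}$. The equations with second index $i$ say that
\begin{equation}\label{row}
X_{\sigma(i)+1+k,\,i}=Z_i^{p^k}\quad(0\le k<f),\qquad
Z_i^q=\pi Z_i+t_iX_{\sigma(i)+1,\,i+1}.
\end{equation}
So a solution is determined by the values $Z_i$. The space $\Sol_{[i,i]}$ is
given by $Z_i^q=\pi Z_i$. It has dimension one, it is spanned by the solution
$Z_i=\xi$, and the Galois action on it is trivial.

Extension by zero $\Sol_{[i,j]}\to\Sol_{[i,j+1]}$ and truncation
$\Sol_{[i,j]}\to\Sol_{[i+1,j]}$ are equivariant. They are linear, as one sees
modulo $\mathfrak b$. Truncation is surjective, since the last equation in
\eqref{row} is monic in $Z_i$, and its kernel is $\Sol_{[i,i]}$. Consequently,
\[
\Sol_{[1,1]}\subset\Sol_{[1,2]}\subset\dots\subset\Sol_{[1,d+1]}
\]
is a Galois stable complete flag, with
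$\Sol_{[1,j]}/\Sol_{[1,i-1]}\cong\Sol_{[i,j]}$. Choose $e_j\in\Sol_{[1,j]}$
with $Z_j=\xi$. In the basis $e_1,\dots,e_{d+1}$, the Galois action is given
by a continuous homomorphism
\[
\rho\colon\Gal(K)\longrightarrow U_{d+1}(q).
\]

\subsection*{End of the proof}

The class $\rho^*x_i$ describes the action on $\Sol_{[i,i+1]}$. The equations
of this space have coefficients in $K_i$. Let $\ol e_i$ and $\ol e_{i+1}$ be
the images of $e_i$ and $e_{i+1}$ in it. Then $\rho^*x_i$ is the restriction
of the class $\chi_i\in H^1(K_i,\F_q)$ defined by
\begin{equation}\label{chi}
\gamma\,\ol e_{i+1}=\ol e_{i+1}+\chi_i(\gamma)\,\ol e_i,\qquad
\gamma\in\Gal(K_i).
\end{equation}
This class does not depend on the choice of the $e_j$.

In the coordinates $(Z_i,Z_{i+1})$, we have $\ol e_i=(\xi,0)$ and
$\ol e_{i+1}=(\xi z,\xi)$ for some $z$. By \eqref{row},
\[
z^q-z=ct_i,\qquad c=\xi^{p^k-q},
\]
where $1\le k\le f-1$ and $k\equiv\sigma(i)-\sigma(i+1)$ modulo $f$. Hence
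\[
m=-v(c)=\frac{q-p^k}{q-1}\cdot\frac{p-2}{p-1}
>\frac{p-1}{p}\cdot\frac{p-2}{p-1}=\frac{p-2}p>\frac1{p-1}.
\]
The kernel of $\chi_i$ is the stabilizer of $z$. By \eqref{chi}, the
difference $\gamma(\xi z)-\xi z$ is congruent modulo $\mathfrak b$ to an
integral multiple of $\xi$. Since $v(\xi)<1/(p-1)$, this gives
$v(\gamma z-z)\ge0$.

Lemma~\ref{ram} now provides $s_i\in\Z/f$ such that $\delta_i(\chi_i^{(s_i)})$
is non-zero, of valuation less than
\[
\frac p{p-1}-\frac{p-2}p=\frac1{p-1}+\frac2p<\frac3{p-1}\le\frac1d .
\]
The isomorphism $K_1\to K_3$ over $\C_p$ with $t_1\mapsto t_3$ carries the
equations of $\Sol_{[1,2]}$ to those of $\Sol_{[3,4]}$, because
$\sigma(1)=\sigma(3)$ and $\sigma(2)=\sigma(4)$. It therefore carries $\chi_1$
to $\chi_3$, and we may take $s_3=s_1$.

By \eqref{product}, $\Delta(\rho^*\omega_{\underline s})$ is a product of $d$
elements of valuation less than $1/d$. It is thus non-zero in $\O_K/p$. Hence
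$\rho^*\omega_{\underline s}\ne0$, and Theorem~\ref{higher} is proved.\qed

\end{document}
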